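# Belief Propagation Decoding of $\mathbb{Z}_m$ and Binary LDPC Codes Implies Linear-Time Quantization with the Dual Codes

Claude

*Autonomous unpublished manuscript*

*Abstract*— This paper converts decoders of low-density parity-check (LDPC) codes into encoders for lossy compression with the dual codes. Suppose a binary ensemble is decodable by belief propagation on some memoryless channel with Bhattacharyya parameter $CB$. Then, for every $\epsilon>0$, a classical linear-time algorithm quantizes a uniform source with the dual code to Hamming distortion $(1-CB)/2+\epsilon$. For $\mathbb{Z}_m$ codes, the quantization error follows the Fourier transform of the Bhattacharyya vector. The conversion applies to every matrix and every local decoder, classical or quantum. In particular, on every bounded-degree ensemble, a classical linear-time algorithm matches the guarantee of decoded quantum interferometry with belief propagation, up to the density evolution threshold.

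The same encoder is then analyzed on irregular low-density generator-matrix ensembles. With explicit degree distributions and no spatial coupling, it approaches the rate-distortion function of every finite-alphabet memoryless source in linear time.

## I. INTRODUCTION

Density evolution (DE) determines the channels on which a low-density parity-check (LDPC) ensemble is decodable by belief propagation (BP) [2]. Wang, Kulkarni, and Poor [1] bounded this set of channels through a few noise measures. The main one is the Bhattacharyya parameter $CB$, which is an $m$-dimensional vector for $\mathbb{Z}_m$ codes. In their work $CB$ is a tool of analysis. We show that it also gives the performance of an algorithm for the dual problem.

The dual of an LDPC code is a low-density generator-matrix (LDGM) code, and the dual problem is quantization: given a random word, find a nearby codeword. Martinian and Yedidia [3] showed that an erasure decoder can be turned into a quantizer for the dual code. Beyond erasures, LDGM codes approach the rate-distortion bound under exhaustive encoding [4], [5]. Decimation heuristics come close to it in simulations, with degree distributions borrowed from channel coding [4], [6] or with spatial coupling [7]; see [8] for recent work. We know of no published proof that an efficient encoder reaches the bound on a standard LDGM ensemble. The bound is reached efficiently by other constructions, such as polar codes [9] and concatenations of short codes.

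On a quantum computer, a general conversion from decoding to quantization is available through Regev's reduction [10]. Decoded quantum interferometry (DQI) [11] combines this reduction with BP to satisfy many equations of a sparse linear system, and it leaves open whether some sparse ensemble gives a quantum advantage. Soft decoders [12] and BP with quantum messages [13], [14] can also be used in the reduction. Limitations of DQI are known for regular ensembles [15] and for MaxCut [16].

Our results are as follows.

1) Every local decoder, classical or quantum, yields a classical quantizer whose error law is determined by the Bhattacharyya vector (*Theorem 2*). This covers every BP-decodable ensemble (*Corollary 1*).
2) DQI with BP is matched by a classical linear-time algorithm on every ensemble of bounded degree (*Corollary 2*).
3) Irregular LDGM ensembles approach the rate-distortion function under the same algorithm (*Theorem 3* and *Corollary 3*).

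The encoder starts from an artificial source word for which a good codeword is known. It then replaces the artificial symbols by the true ones, one at a time, and repairs the codeword locally. Each replacement is an exact Gibbs sampling step in which the true symbol serves as the randomness, so errors do not accumulate.

Several ingredients have precedents. Local repair along a sequence of instances is used in [17] and [18], and comparison of a quantizer with a channel coding experiment is used in [9]. The quantity that controls our encoder is a point-to-set correlation [19]. Its relation to the decoding error is a local form of Renes's channel duality [20]. The entropy computation in Section VI is in the spirit of the area theorem [21].

Section II fixes the definitions, and Section III introduces local decoders and recalls existing results. Section IV gives the encoder. Section V derives its performance from that of a decoder, and Section VI treats the rate-distortion bound. Section VII compares the guarantees, and Section VIII concludes.

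## II. FORMULATION

Logarithms are natural, $\omega=\exp(2\pi\sqrt{-1}/m)$, and $\|\cdot\|_{TV}$ is half the $\ell_1$ norm. Running time counts arithmetic operations and random draws.

### A. Channels and Noise Measures

The following definition treats classical and quantum decoders together. Inner products are conjugate-linear in the first argument.

*Definition 1 (Circulant Channels):* A circulant channel is a family of unit vectors $\{\phi_x\}_{x\in\mathbb{Z}_m}$ in a Hilbert space such that $\langle\phi_x,\phi_{x'}\rangle=\kappa(x'-x)$ for some function $\kappa$.

A classical channel with densities $f(y|x)$ is represented by $\phi_x=\sqrt{f(\cdot|x)}$. The inner products are then the pairwise Bhattacharyya parameters. Every $m$-ary-input/symmetric-output channel of [1] is therefore circulant, with $\kappa(x)=CB(0\to x)$. Every binary-input channel, symmetric or not, is circulant with $\kappa=(1,CB)$.

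Define the *dual noise* of the channel by

$$Q(z)=\frac1m\sum_{x\in\mathbb{Z}_m}\kappa(x)\,\omega^{-xz}. \tag{1}$$

*Lemma 1:* $Q$ is a probability distribution on $\mathbb{Z}_m$. There are orthogonal vectors $v_z$ with $\|v_z\|^2=Q(z)$ and $\phi_x=\sum_z\omega^{xz}v_z$.

The proof is in APPENDIX I.

Examples:

- For $m=2$, $Q(1)=(1-CB)/2$.
- Any distribution $Q$ is the dual noise of the pure-state channel $\phi_x=\sum_z\sqrt{Q(z)}\,\omega^{xz}|z\rangle$. This is the channel decoded in Regev's reduction.

### B. Quantizers and Test Channels

Let $\mathbf G\in\mathbb{Z}_m^{n\times k}$ and $\mathbf d\in\mathbb{Z}_m^n$. The quantizer has codewords

$$\mathbf x(\mathbf u)=\mathbf G\mathbf u+\mathbf d,\qquad \mathbf u\in\mathbb{Z}_m^k,$$

and rate $(k/n)\ln m$. The associated LDPC code is $\{\mathbf c:\mathbf G^{\mathsf T}\mathbf c=\mathbf 0\}$. Thus the rows of $\mathbf G$ are the variable nodes of the LDPC code, and the columns are its check nodes.

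A *test channel* is a channel $W(s|x)$ from $\mathbb{Z}_m$ to a finite set. For a uniform input $X$, write $P_S$ for the law of the output $S$ and $I(W)=I(X;S)$. The source $\mathbf T=(T_1,\dots,T_n)$ is i.i.d. with law $P_S$. We compare the encoder with the law

$$\Pi(\mathbf u,\mathbf s)=m^{-k}\prod_{a=1}^nW(s_a\,|\,x_a(\mathbf u)), \tag{2}$$

which describes the transmission of a random codeword over $W$.

### C. The Graph Ensemble

We use the equiprobable ensemble $\mathcal C^n(\lambda,\rho)$ of [1], [2], with bounded degrees. Here $\lambda_i$ and $\rho_j$ are the fractions of edges at rows of degree $i$ and at columns of degree $j$. The sockets are matched uniformly, and each entry of $\mathbf G$ is the corresponding number of edges modulo $m$. We have

$$\frac kn=\frac{\sum_j\rho_j/j}{\sum_i\lambda_i/i}. \tag{3}$$

We use one standard fact [2]. As $n\to\infty$, the neighborhood of fixed radius of a random row converges in law to a random tree. In that tree the degrees are independent, and those below the root have laws $\lambda$ and $\rho$.

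## III. LOCAL DECODERS & EXISTING RESULTS

### A. Blocks and Local Decoders

A *block* for row $a$ is a set $B_a$ of columns. Let $N_a$ consist of $a$ and all rows with a nonzero entry in a column of $B_a$. The *local code* $\mathcal L_a\subseteq\mathbb{Z}_m^{N_a}$ consists of the words satisfying the parity checks in $B_a$.

*Definition 2 (Local Decoders):* Let $\mathbf c$ be uniform on $\mathcal L_a$, and put $\Phi_{\mathbf c}=\bigotimes_{b\in N_a}\phi_{c_b}$. A local decoder is a family of positive semidefinite operators $\{M_x\}_{x\in\mathbb{Z}_m}$ summing to the identity. Its error probability is

$$\delta_a=1-\mathsf E\,\langle\Phi_{\mathbf c},M_{c_a}\Phi_{\mathbf c}\rangle .$$

For a classical decoder, $M_x$ is multiplication by the probability of deciding $x$ at the received word. Then $\delta_a$ is the usual probability of misjudging $c_a$.

For the ensemble we use the *support tree blocks* of depth $l$. If the neighborhood of radius $2l+1$ of row $a$ is cycle-free, $B_a$ is the set of columns within distance $2l-1$ of $a$. Otherwise $B_a=\emptyset$. On a cycle-free neighborhood, $l$ iterations of BP form a local decoder, and so do $l$ iterations of BP with quantum messages.

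Let $p_e^{(l)}$ be the error probability of a given local decoder, averaged over the limiting tree. The ensemble is *decodable* if $p_e^{(l)}\to0$ for some choice of local decoders. For BP this is the usual DE criterion.

### B. Existing Results

The following two results are stated for comparison and are not used in the proofs.

*1) Erasure Channels:* If the erasure decoder of a binary LDPC code recovers a set of positions, the equations of $\mathbf G\mathbf u=\mathbf T$ in those positions can be solved in linear time [3]. On an erasure channel $CB$ is the erasure probability, so the resulting Hamming distortion is $(1-CB)/2$.

*2) The Quantum Reduction:* Suppose the binary LDPC code can be decoded efficiently from a fraction $p$ of random errors. For uniform $\mathbf T$, DQI satisfies an expected fraction of the equations $\mathbf G\mathbf u=\mathbf T$ that approaches $\frac12+\sqrt{p(1-p)}$ [11]. The binary symmetric channel (BSC) has $CB=2\sqrt{p(1-p)}$, so the distortion is again $(1-CB)/2$.

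## IV. THE ENCODER

Fix $\mathbf G$, $\mathbf d$, $W$, and blocks $B_1,\dots,B_n$. For $(\mathbf U,\mathbf S)\sim\Pi$, let $\pi_a$ be the conditional law of $S_a$ given all other symbols of $\mathbf S$ and all symbols of $\mathbf U$ outside $B_a$. Put

$$\gamma_a=\mathsf E\,\|\pi_a-P_S\|_{TV},\qquad \bar\gamma=\frac1n\sum_a\gamma_a. \tag{4}$$

The encoder first draws $\mathbf U$ uniformly and draws $\mathbf S$ by passing $\mathbf x(\mathbf U)$ through $W$. It then performs the following steps for $a=1,\dots,n$.

1) Compute $\pi_a$ from the current $(\mathbf U,\mathbf S)$.
2) With probability $\min\{1,\pi_a(T_a)/P_S(T_a)\}$, set $S_a=T_a$. Otherwise draw $S_a$ from the distribution proportional to $\max\{\pi_a-P_S,0\}$.
3) Redraw the symbols of $\mathbf U$ in $B_a$ from their conditional law under $\Pi$, given $\mathbf S$ and the remaining symbols of $\mathbf U$.

The output is the final $\mathbf U$.

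*Theorem 1:* The final pair $(\mathbf U,\mathbf S)$ has law $\Pi$, and $\mathsf P(S_a\ne T_a)=\gamma_a$ for every $a$. Hence, for every function $\Delta$ with values in $[0,1]$,

$$\left|\mathsf E\,\frac1n\sum_a\Delta(T_a,x_a(\mathbf U))-\mathsf E_\Pi\,\frac1n\sum_a\Delta(S_a,x_a(\mathbf U))\right|\le\bar\gamma. \tag{5}$$

Moreover, the law of $(\mathbf U,\mathbf T)$ is within total variation distance $\sum_a\gamma_a$ of $\Pi$.

*Proof:* The initial pair has law $\Pi$. Suppose this still holds just before row $a$ is processed. The current pair depends only on $T_1,\dots,T_{a-1}$ and on private randomness, so it is independent of $T_a$. Given the current pair, Step 2 therefore produces the value $s$ with probability

$$\min\{P_S(s),\pi_a(s)\}+\max\{\pi_a(s)-P_S(s),0\}=\pi_a(s).$$

Steps 2 and 3 together redraw $S_a$ and the symbols in $B_a$ from their joint conditional law under $\Pi$. This preserves $\Pi$, which completes the induction.

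Given the current pair, Step 2 leaves $S_a\neq T_a$ with probability $\|\pi_a-P_S\|_{TV}$. The expectation of this quantity is $\gamma_a$, and $S_a$ is never changed again. Both remaining claims follow from this coupling of $\mathbf S$ and $\mathbf T$. ∎

*Note:* Steps 1 and 3 involve only the rows in $N_a$. Enumeration performs them in time $m^{|B_a|}$ times a polynomial in $n$ and $k$. If the graph between $B_a$ and $N_a$ is cycle-free, the sum-product algorithm followed by sampling from the root performs them exactly. For fixed alphabets, its cost is linear in the number of edges at the rows in $N_a$. With support tree blocks of fixed depth, the whole encoder runs in time $O(n)$.

## V. FROM DECODERS TO ENCODERS

### A. Arbitrary Matrices

*Theorem 2:* Let $m\ge2$, and let $\mathbf G$, $\mathbf d$, and the blocks be arbitrary. Consider a circulant channel with dual noise $Q$, and suppose that row $a$ has a local decoder with error probability $\delta_a$. Then, for the test channel $W(s|x)=Q(s-x)$,

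$$\gamma_a\le\sqrt{2\delta_a}. \tag{6}$$

Consequently, on a uniform source the encoder satisfies, for every $g:\mathbb{Z}_m\to[0,1]$,

$$\left|\mathsf E\,\frac1n\sum_ag\big(T_a-x_a(\mathbf U)\big)-\sum_zQ(z)g(z)\right|\le\sqrt{\frac2n\sum_a\delta_a}. \tag{7}$$

*Proof:* Write $B$, $N$, and $\mathcal L$ for $B_a$, $N_a$, and $\mathcal L_a$. Let $V\subseteq\mathbb{Z}_m^N$ be generated by the columns in $B$, restricted to $N$. Then $\mathcal L$ is the annihilator of $V$, and so $V$ is the annihilator of $\mathcal L$. For $\mathbf c$ uniform on $\mathcal L$,

$$\mathsf E\,\omega^{\mathbf c\cdot\mathbf z}=\begin{cases}1&\text{if }\mathbf z\in V\\0&\text{otherwise.}\end{cases} \tag{8}$$

Under $\Pi$, the vector $\mathbf Z=\mathbf S-\mathbf x(\mathbf U)$ is i.i.d. with law $Q$. Let $\mu$ be the law of the coset $\mathbf Z_N+V$. With $\mathbf 1_a$ denoting the unit vector at $a$, put

$$\mu_t(w)=\mu(w+t\mathbf 1_a),\qquad\bar\mu=\frac1m\sum_{t\in\mathbb{Z}_m}\mu_t .$$

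We express the encoder and the decoder in terms of $\mu$.

*1) The encoder.* Let $w=\mathbf Z_N+V$. To compute $\pi_a$, sum (2) over the symbols in $B$. The rows outside $N$ contribute a constant factor. As the symbols in $B$ vary, the noise vector on $N$ runs through a coset of $V$ and visits each element equally often. Therefore

$$\pi_a(S_a+t)=\frac{\mu_t(w)}{m\bar\mu(w)}.$$

The law $P_S$ is uniform, so the distance in (4) equals

$$h(w)=\frac1{2m\bar\mu(w)}\sum_t|\mu_t(w)-\bar\mu(w)|.$$

Both $h$ and $\bar\mu$ are invariant under $w\mapsto w+\mathbf 1_a$. Summing over cosets with $\bar\mu(w)>0$, we obtain

$$\gamma_a=\sum_w\mu(w)h(w)=\sum_w\bar\mu(w)h(w)=\|\mu-\bar\mu\|_{TV}. \tag{9}$$

*2) The decoder.* By *Lemma 1*, $\Phi_{\mathbf c}=\sum_{\mathbf z}\omega^{\mathbf c\cdot\mathbf z}v_{\mathbf z}$, where the vectors $v_{\mathbf z}=\bigotimes_{b\in N}v_{z_b}$ are orthogonal. For $\mathbf c\in\mathcal L$, the phase depends only on the coset of $\mathbf z$. Thus

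$$\Phi_{\mathbf c}=\sum_w\omega^{\mathbf c\cdot w}v_w,\qquad v_w=\sum_{\mathbf z\in w}v_{\mathbf z},\qquad\|v_w\|^2=\mu(w).$$

Put $O_t=\sum_x\omega^{tx}M_x$, so that $M_x=\frac1m\sum_t\omega^{-tx}O_t$. For any vectors $\xi,\xi'$, the Cauchy–Schwarz inequality gives

$$|\langle\xi,O_t\xi'\rangle|\le\sum_x\|M_x^{1/2}\xi\|\,\|M_x^{1/2}\xi'\|\le\|\xi\|\,\|\xi'\| .$$

Using (8), we get

$$\begin{aligned}1-\delta_a&=\frac1m\sum_t\sum_{w,w'}\mathsf E\left\{\omega^{\mathbf c\cdot(w'-w-t\mathbf 1_a)}\right\}\langle v_w,O_tv_{w'}\rangle\\&=\frac1m\sum_t\sum_w\langle v_w,O_tv_{w+t\mathbf 1_a}\rangle\;\le\;\frac1m\sum_t\alpha_t,\end{aligned} \tag{10}$$

where $\alpha_t=\sum_w\sqrt{\mu(w)\mu_t(w)}$.

*3) Combination.* By the Cauchy–Schwarz inequality,

$$\|\mu-\mu_t\|_{TV}\le\tfrac12\|\sqrt\mu-\sqrt{\mu_t}\|_2\,\|\sqrt\mu+\sqrt{\mu_t}\|_2\le\sqrt{2(1-\alpha_t)}.$$

Now (9), the triangle inequality, Jensen's inequality, and (10) give

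$$\gamma_a\le\frac1m\sum_t\sqrt{2(1-\alpha_t)}\le\sqrt{2\delta_a}.$$

Finally, (7) follows from (5), (6), and Jensen's inequality. ∎

*Note 1:* The proofs of *Theorems 1* and *2* are unchanged if each row has its own channel.

*Note 2:* There is a converse when all measurements are allowed. Let $\hat v_w$ be orthonormal vectors with $v_w=\sqrt{\mu(w)}\,\hat v_w$, enlarging the space if necessary. The operators $O_t=\sum_w\hat v_w\hat v_{w+t\mathbf 1_a}^*$ form a unitary representation of $\mathbb{Z}_m$ on their span. Its spectral projections give a decoder that attains equality in (10), as in [20]. Since $1-\alpha_t\le\|\mu-\mu_t\|_{TV}\le2\gamma_a$, this decoder has $\delta_a\le2\gamma_a$. Thus $\gamma_a$ is small exactly when some local quantum decoder has small error.

### B. LDPC Ensembles

*Corollary 1:* Suppose the $\mathbb{Z}_m$ ensemble $\mathcal C^n(\lambda,\rho)$ is decodable on a circulant channel with dual noise $Q$. For every $\epsilon>0$ there is a classical encoder, running in time $O(n)$, with the following property. For all large $n$ and all $g:\mathbb{Z}_m\to[0,1]$, the left-hand side of (7), averaged over the ensemble, is at most $\epsilon$. For $m=2$, the expected Hamming distortion is at most $(1-CB)/2+\epsilon$.

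*Proof:* Use support tree blocks of depth $l$. The expected fraction of rows whose neighborhood contains a cycle tends to zero, and these rows have $\gamma_a\le1$. By (6), the convergence in Section II-C, and Jensen's inequality,

$$\limsup_{n\to\infty}\mathsf E\,\bar\gamma\le\sqrt{2p_e^{(l)}}.$$

Choose $l$ so that the right-hand side is less than $\epsilon$, and apply (5). For $m=2$, take $g(z)=z$. ∎

No assumption is made on $\lambda_2$, on the block error probability, or on the minimum distance. Each rigorous lower bound on decodable thresholds in [1] thus becomes a distortion guarantee for the dual code.

### C. Decoded Quantum Interferometry

*Corollary 2:* Let $p^*$ be the BP threshold of a binary ensemble on the BSC, and let $p<p^*$ and $\epsilon>0$. For $\mathbf G$ drawn from the ensemble, uniform $\mathbf T$, and all large $n$, a classical algorithm running in time $O(n)$ satisfies an expected fraction at least

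$$\tfrac12+\sqrt{p(1-p)}-\epsilon$$

of the equations $\mathbf G\mathbf u=\mathbf T$.

*Proof:* Apply *Corollary 1* with $\mathbf d=\mathbf 0$ and $CB=2\sqrt{p(1-p)}$. ∎

This is the DQI value of Section III-B. Hence no choice of fixed degree distributions gives DQI with BP, operated below the DE threshold, an asymptotic advantage in the fraction of satisfied equations.

Replacing BP by a quantum decoder on the support tree does not change this conclusion. Regev's reduction aims to produce a codeword whose difference from $\mathbf T$ follows $Q$, by decoding the pure-state channel of Section II-A. *Corollary 1* applied to that channel gives the same error statistics classically, over any $\mathbb{Z}_m$.

The matrix also need not be random. By *Theorem 2* and the Note in Section IV, the classical algorithm runs in polynomial time whenever each block is cycle-free or has size $O(\log n)$.

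*Note:* These statements do not cover algebraic decoders, such as the Reed–Solomon decoder in [11], or decoders that use global Gaussian elimination.

## VI. THE RATE-DISTORTION BOUND

The encoder needs only that $\bar\gamma$ be small. We now verify this directly for general test channels. In this section $m$ is prime and the offset $\mathbf d$ is uniform, which corresponds to the coset symmetrization in [1].

### A. A One-Dimensional Noise Measure

For an observation $Y$ of a uniform symbol $\sigma\in\mathbb{Z}_m$, put

$$\beta(Y)=\max_{h\ne0}\mathsf E\,\big|\mathsf E\{\omega^{h\sigma}\,|\,Y\}\big|^2 .$$

For $m=2$, this equals $1-SB$, where $SB$ is the soft bit value used in [1]. By Jensen's inequality, $\beta$ does not increase under degradation.

*Lemma 2:* For prime $m$,

$$\tfrac12\beta(Y)\le I(\sigma;Y)\le(m-1)\beta(Y),\qquad\beta(Y)\le1-\frac{8H(\sigma|Y)^2}{m^4}.$$

The proof is in APPENDIX II.

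### B. Degree Distributions

Given $0<I^*<R$, put

$$r=\frac R{\ln m},\qquad\eta=\frac{8(1-I^*/R)^2(\ln m)^2}{m^4}\in(0,1),$$

and fix an integer $K\ge3$ such that

$$(m-1)(1-\eta)^{K-2}<r\eta. \tag{11}$$

For an integer $J\ge1$, let $L=\lceil rJ\rceil$ and

$$\lambda(x)=\frac1L\sum_{i=K}^{K+L-1}x^{i-1},\qquad\rho(x)=\frac1J\sum_{j=1}^Jx^{j-1}. \tag{12}$$

*Theorem 3:* The rate of the ensemble (12) tends to $R$ as $J\to\infty$. For every $J$ and every test channel with $I(W)\le I^*$, the support tree blocks of depth $l$ satisfy

$$\lim_{l\to\infty}\limsup_{n\to\infty}\mathsf E\,\bar\gamma=0 .$$

*Proof:* By (3),

$$\frac kn=\frac LJ\cdot\frac{\sum_{j=1}^J1/j}{\sum_{i=K}^{K+L-1}1/i},$$

which tends to $r$. This proves the first claim.

For the second claim, define observations $A_l$ and $F_l$ of a uniform symbol $\sigma$ recursively, starting from $A_0=\sigma$.

- To form $F_l$, draw $i$ with probability $\lambda_i$ and draw a uniform offset $d$. Draw independent uniform symbols $\sigma_1,\dots,\sigma_{i-1}$, with independent observations $A_l^1,\dots,A_l^{i-1}$ of type $A_l$. Pass $X=d+\sigma+\sigma_1+\dots+\sigma_{i-1}$ through $W$ to obtain $S$. Set $F_l=(i,d,S,A_l^1,\dots,A_l^{i-1})$.
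- To form $A_{l+1}$, draw $j$ with probability $\rho_j$. List $j-1$ observations of type $F_l$, independent given $\sigma$.

The conditioning in $\pi_a$ reveals the column symbols just outside the support tree and all symbols $S_b$ with $b\ne a$. In the limiting tree, it therefore supplies an observation of type $A_l$ for each column adjacent to the root. These column–observation pairs are independent.

Since $A_0$ is noiseless and both constructions preserve degradation, $A_{l+1}$ is a degraded version of $A_l$. Hence $I_l=I(\sigma;A_l)$ and $\beta_l=\beta(A_l)$ are non-increasing. We first bound their limits away from the noiseless values, by computing the information in $F_l$ from both ends of an edge. Below, $F_l$ is independent of $A_l$ and $A_{l+1}$ given $\sigma$.

*1) Rows.* Let $g_i$ be the entropy of the output of $W$, given a uniform offset and observations of type $A_l$ of $i$ independent uniform symbols. The input to $W$ is the sum of the offset and these symbols. Then $H(S|X)\le g_i\le H(S)$.

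For a row of degree $i$,

$$I(\sigma;S\,|\,d,A_l,A_l^1,\dots,A_l^{i-1})=g_i-g_{i-1},$$

because once $\sigma$ is known it can be absorbed into the offset. The components of $F_l$ other than $S$ are independent of $(\sigma,A_l)$. The weights $\lambda_i$ are equal, so the average telescopes:

$$I(\sigma;F_l\,|\,A_l)=\frac{g_{K+L-1}-g_{K-1}}L\le\frac{I^*}L. \tag{13}$$

*2) Columns.* Let $f_j$ be the information about $\sigma$ in $j$ conditionally independent observations of type $F_l$, with $f_0=0$. Then $I_{l+1}=\frac1J\sum_{j=1}^Jf_{j-1}\le f_J$. This average also telescopes:

$$I(\sigma;F_l\,|\,A_{l+1})=\frac1J\sum_{j=1}^J(f_j-f_{j-1})=\frac{f_J}J\ge\frac{I_{l+1}}J. \tag{14}$$

*3) Combination.* Realize $A_{l+1}$ as a degraded version of $A_l$. The chain rule gives

$$I(\sigma;F_l\,|\,A_{l+1})\le I(\sigma;A_l,F_l\,|\,A_{l+1})=I_l-I_{l+1}+I(\sigma;F_l\,|\,A_l).$$

Since $I_l-I_{l+1}\to0$, inequalities (13) and (14) imply

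$$\lim_lI_l\le\frac JLI^*\le\frac{I^*}R\ln m .$$

Thus $\lim_lH(\sigma|A_l)\ge(1-I^*/R)\ln m$. By *Lemma 2*, the limit $\beta_\infty$ of $\beta_l$ satisfies

$$\beta_\infty\le1-\eta. \tag{15}$$

*4) Convergence to zero.* In the construction of $F_l$, the input $X$ is uniform and independent of the offset and of all pairs $(\sigma_b,A_l^b)$. Therefore

$$\mathsf E\{\omega^{h\sigma}|F_l\}=\omega^{-hd}\,\mathsf E\{\omega^{hX}|S\}\prod_{b=1}^{i-1}\mathsf E\{\omega^{-h\sigma_b}|A_l^b\},$$

and so $\beta(F_l)\le\lambda(\beta_l)$. Mutual information is subadditive over conditionally independent observations, which gives $I_{l+1}\le\frac{J-1}2I(\sigma;F_l)$. Applying *Lemma 2* twice,

$$\beta_{l+1}\le2I_{l+1}\le(m-1)J\lambda(\beta_l).$$

Let $l\to\infty$, and use $J/L\le1/r$ and (15):

$$\beta_\infty\le\frac{m-1}r\cdot\frac{\beta_\infty^{K-1}}{1-\beta_\infty}\le\frac{(m-1)(1-\eta)^{K-2}}{r\eta}\,\beta_\infty .$$

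By (11), $\beta_\infty=0$.

*5) The root.* The root has degree at least $K$. Let $Y$ consist of its degree, its offset, and the observations of its columns, and let $X$ be its codeword symbol. The Fourier coefficients of the law of $X$ given $Y$ factor as in part 4. Hence $\beta(Y)\le\beta_l^K$, and

$$I(S;Y)\le I(X;Y)\le(m-1)\beta_l^K .$$

The law of $S$ given $Y$ is $\pi_a$, and its unconditional law is $P_S$. Pinsker's and Jensen's inequalities, with the convergence in Section II-C, give

$$\limsup_{n\to\infty}\mathsf E\,\bar\gamma\le\sqrt{(m-1)\beta_l^K/2}.$$

The right-hand side tends to zero as $l\to\infty$. ∎

*Note:* The ensemble depends on the test channel only through the bound $I^*$. One ensemble thus serves all $m$-ary-input test channels below that bound.

### C. General Sources

*Corollary 3:* Consider a memoryless source on a finite alphabet, a finite reproduction alphabet $\hat{\mathcal S}$, and a distortion measure with values in $[0,1]$. Let $D$ be an achievable distortion, let $R(D)$ be the rate-distortion function, and let $\epsilon>0$. There exist a prime $m$, a symbol mapper $\psi:\mathbb{Z}_m\to\hat{\mathcal S}$, and an ensemble (12) of rate at most $R(D)+\epsilon$ with the following property. The encoder runs in time $O(n)$, and for all large $n$ the reproduction $(\psi(x_a(\mathbf U)))_{a\le n}$ has expected distortion at most $D+\epsilon$.

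*Proof:* We use a mapper as in [22]. Let $(S,\hat S)$ attain $R(D)$, and choose a prime $m\ge2|\hat{\mathcal S}|/\epsilon$. Generate $\hat S$ as a function of a uniform variable $\theta\in[0,1)$, assigning one interval to each letter. Then generate $S$ from $\hat S$.

Put $X=\lfloor m\theta\rfloor$, and let $W$ be the law of $S$ given $X$. The symbol $X$ is uniform, and $P_S$ is exactly the source law. Since $X\to\hat S\to S$ is a Markov chain, $I(W)\le R(D)$.

Let $\psi(x)$ be the letter assigned to $\theta=x/m$. Fewer than $|\hat{\mathcal S}|$ of the intervals $[x/m,(x+1)/m)$ contain two letters. Hence $\mathsf P(\psi(X)\ne\hat S)\le\epsilon/2$, and the expected distortion between $S$ and $\psi(X)$ is at most $D+\epsilon/2$.

Apply *Theorem 3* with $I^*=R(D)+\epsilon/4$ and $R=R(D)+\epsilon/2$. Choose $J$ so that the rate is at most $R(D)+\epsilon$, and choose $l$ so that $\mathsf E\,\bar\gamma\le\epsilon/2$ for all large $n$. The uniform offset makes each $x_a(\mathbf U)$ uniform under $\Pi$. The claim now follows from (5). ∎

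For the uniform binary source with Hamming distortion, one may take $m=2$ and let $W$ be the BSC with crossover probability $D$. No mapper is needed. The offset can also be dropped, since $\mathbf T-\mathbf d$ is again uniform.

## VII. PERFORMANCE COMPARISONS

TABLE I lists distortions for the uniform binary source at a rate of $1/2$ bit per symbol. The first four rows apply *Corollary 1* to the regular $(3,6)$ ensemble. They use the numerically computed DE thresholds in [1, Table I] and have the same accuracy. The next two rows show the best values that capacity permits for conversions based on the erasure channel or the BSC.

| Ensemble | Channel decoded | $CB$ | Distortion |
|---|---|---|---|
| $(3,6)$ | Erasure, probability $0.4294$ | $0.429$ | $0.285$ |
| $(3,6)$ | Z-channel, $p_{1\to0}=0.2304$ | $0.480$ | $0.260$ |
| $(3,6)$ | Gaussian, noise deviation $0.879$ | $0.524$ | $0.238$ |
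| $(3,6)$ | BSC, $p=0.0837$ | $0.554$ | $0.223$ |
| Capacity limit | Erasure, probability $0.5$ | $0.500$ | $0.250$ |
| Capacity limit | BSC, $p=0.110$ | $0.626$ | $0.187$ |
| (12), in the limit | None (*Theorem 3*) | — | $0.110$ |

TABLE I

DISTORTIONS AT RATE $1/2$. THE SHANNON LIMIT IS $0.110$.

The first row is the guarantee of [3], and the fourth is that of DQI with BP. The last row is below the DQI value for every classical BSC decoder at this rate.

## VIII. CONCLUSIONS

Local decodability of a linear code implies efficient classical quantization with its dual, and the Bhattacharyya vector determines the error statistics. This extends the erasure duality to general channels and matches DQI with BP on sparse ensembles. On suitable irregular ensembles, the same encoder approaches the rate-distortion function.

The results are asymptotic and concern random source words. The constant in the running time is exponential in the depth $l$, and the degrees in (12) are exponential in the inverse gap to the rate-distortion function. We have not proved that the decimation heuristics of [4], [6], [7] reach the bound.

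A tight outer bound on the decodable $CB$ of classical channels was conjectured in [1], and we have not settled that conjecture. By *Corollary 1*, it amounts to identifying the channel whose BP decoder gives the best quantization guarantee.

## APPENDIX I
## PROOF OF *Lemma 1*

Put $v_z=\frac1m\sum_x\omega^{-xz}\phi_x$. Fourier inversion gives $\phi_x=\sum_z\omega^{xz}v_z$. Substituting $x'=x+h$,

$$\langle v_z,v_{z'}\rangle=\frac1{m^2}\sum_x\omega^{x(z-z')}\sum_h\kappa(h)\,\omega^{-hz'} .$$

This equals $Q(z)$ if $z=z'$, and zero otherwise. Hence $Q(z)\ge0$ and $\sum_zQ(z)=\|\phi_0\|^2=1$. ∎

## APPENDIX II
## PROOF OF *Lemma 2*

Let $\nu$ be the law of $\sigma$ given $Y$, let $\hat\nu(h)=\sum_x\nu(x)\omega^{hx}$, and let $\nu_0$ be the uniform law. For $h\ne0$, Pinsker's inequality gives

$$|\hat\nu(h)|^2\le\|\nu-\nu_0\|_1^2\le2D_{KL}(\nu\|\nu_0).$$

The bound $\ln y\le y-1$ and Parseval's identity give

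$$D_{KL}(\nu\|\nu_0)\le m\sum_x\nu(x)^2-1=\sum_{h\ne0}|\hat\nu(h)|^2 .$$

Taking expectations proves the first two inequalities.

For the third, let $q=\sum_{x\ne x'}\nu(x)\nu(x')$. Since $m$ is prime, $h(x-x')\ne0$ whenever $h\ne0$ and $x\ne x'$. Therefore

$$1-|\hat\nu(h)|^2=\sum_{x\ne x'}\nu(x)\nu(x')\left(1-\cos\frac{2\pi h(x-x')}m\right)\ge2q\sin^2\frac\pi m\ge\frac{8q}{m^2}.$$

By Jensen's inequality, the bound $\ln y\le y-1$, and the Cauchy–Schwarz inequality,

$$H(\nu)\le\ln\Big(\sum_x\sqrt{\nu(x)}\Big)^2\le\sum_{x\ne x'}\sqrt{\nu(x)\nu(x')}\le m\sqrt q .$$

Thus $H(\sigma|Y)^2\le m^2\,\mathsf E\,q$, and the third inequality follows. ∎
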